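\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rmk}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{Symmetric gapped surfaces of $\Z_2$ topological insulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

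\begin{document}

\begin{abstract}
We consider a three-dimensional band insulator with time-reversal symmetry of fermionic type. If its strong $\Z_2$ invariant is non-zero, no symmetric one-body boundary condition opens a gap on its surface. We prove that interactions do. For every such insulator we construct an exponentially decaying surface interaction, which conserves charge and is time-reversal invariant, such that a cubic sample has a unique ground state and a spectral gap bounded below uniformly in its size. The surface carries deconfined excitations with one quarter of the electron charge. Symmetric gapped surfaces were predicted in 2013 on physical grounds; we obtain them from a lattice Hamiltonian whose bulk is the given band insulator. The construction uses additional degrees of freedom on the surface, including superconducting rotors.
\end{abstract}

\maketitle
\tableofcontents

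\section{Introduction}

Insulators with time-reversal symmetry of fermionic type fall into classes labelled by integers modulo $2$. There is one such label in dimension two \cite{KM}, and there are four in dimension three \cite{FKM}. Fiorenza, Monaco and Panati \cite{FMP} identified these labels as the obstructions to a periodic and time-reversal symmetric Bloch frame, and constructed such a frame, cell by cell, when they vanish.

The physical interest of these obstructions comes from the boundary. If the strong invariant $\nu_0$ of a three-dimensional insulator is non-zero, then the half-space Hamiltonian is gapless for every one-body boundary condition that conserves charge and respects time reversal \cite{FKM,Ku,AMZ}. A gap can be opened by a magnetic coating, which breaks time reversal, or by a superconducting one, which breaks charge conservation \cite{FK}. It is natural to ask whether interacting electrons face the same alternative.

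In 2013, four groups argued that they do not \cite{BNQ,CFV,MKF,WPS}. They proposed that the surface can be gapped with both symmetries intact, at the price of excitations with fractional charge. The route taken in \cite{MKF,WPS} starts from the superconducting surface and restores charge conservation by condensing vortices whose winding number is a multiple of eight. The proposal has since been supported by arrays of coupled wires \cite{MEA} and by weakly coupled continuum field theories \cite{SW}. Soluble models of Walker--Wang type exhibit related surface orders on specially designed bulk Hamiltonians \cite{CFV}. For bosonic phases described by group cohomology, Wang, Wen and Witten \cite{WWW} gave a general lattice construction, in which the symmetry is extended by a finite group that is then gauged. Field-theoretic developments of this method are in \cite{KOT,DYY}. To our knowledge, however, no symmetric local termination of an actual band insulator with $\nu_0=1$ has been proved to have a spectral gap.

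In this paper we construct one, for every finite-range periodic insulator in this symmetry class, and in the presence of a potential smaller than the gap (Theorem \ref{thm:main}). We also show that its surface has deconfined fractional excitations (Theorem \ref{thm:anyons}).

The argument has three parts. In Section \ref{sec:onebody} we show that the obstruction disappears if we may use orbitals whose charges are multiples of $1/4$: there is then a covariant family of gapped superconducting terminations, parametrized by the sphere $S^7$ instead of a circle. The existence theorem of \cite{FMP} enters here. In Sections \ref{sec:textures} and \ref{sec:state} we let the point of $S^7$ vary slowly along the surface and superpose the resulting ground states. The high connectivity of $S^7$ allows us to avoid all defects and to cancel all Berry phases locally. In Section \ref{sec:gauge} we eliminate the fractional charges from the microscopic description by means of a $\Z_8$ gauge field.

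The overall plan follows the physical picture of \cite{MKF,WPS,WWW}. The idea of restoring a symmetry by disordering a mass with values in a highly connected space is due to Kitaev \cite{Ki} and Wen \cite{We}; see also \cite{MFM}. Our coupling to the gauge field is of the kind used in \cite{LG}, and rotor Hamiltonians with a similar discontinuous dependence on the phases appear in \cite{TPF}. The method makes no use of a Dirac approximation for the surface states, and it gives the ground state in closed form.

\section{Setting and main results}

\subsection{Statement of the problem and main results}

Let $\Theta$ be an antiunitary operator on $\C^m$ with $\Theta^2=-1$, acting site by site on $\ell^2(\Z^3;\C^m)$. The Fermi energy is set to zero.

\begin{assumption}\label{ass}
The one-body Hamiltonian is $h=h_0+h_1$, where $h_0$ and $h_1$ are self-adjoint and commute with $\Theta$. The operator $h_0$ is translation invariant, of finite range and invertible. The operator $h_1$ is on-site, and $\norm{h_1}<\|h_0^{-1}\|^{-1}$.
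\end{assumption}

No condition is imposed on the four $\Z_2$ invariants of $h_0$. The case of interest is $\nu_0=1$.

The sample is the cube $\Lambda=\{0,\dots,L\}^3$, and $h_\Lambda$ is the compression of $h$ to it. Distances are measured in the sup norm, and $B(x,r)$ is the closed ball. We write $X$ for the boundary of $[0,L]^3$, $D(x)$ for the distance from $x$ to $X$, and $\Lambda_w=\{x\in\Lambda: D(x)\le w\}$ for the surface layer of thickness $w$. If $\ell$ divides $L$, then $X$ is tiled by squares of side $\ell$, with vertex set $\cV=X\cap\ell\Z^3$. We fix an orientation of the edges.

\begin{dfn}[Terminated sample]\label{dfn:sample}
Given $w$ and $\ell$, we add to the electrons in $\Lambda$:
\begin{itemize}
\item $16m$ Kramers pairs of electron orbitals at each site of $\Lambda_w$;
\item a rotor $\theta_v\in\R/2\pi\Z$ and a spin $s_v=\pm1$ at each vertex $v\in\cV$;
\item a variable $z_e\in\Z_8$ on each edge $e$, located at its initial vertex.
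\end{itemize}
States are square-integrable functions $\psi(\theta,s,z)$ with values in the Fock space $\mathfrak F$ of all electron orbitals. With $N$ the electron number and $\Gamma(\Theta)$ the second quantization of $\Theta$, the \emph{charge} $Q$ and \emph{time reversal} $T$ are given by
\begin{equation}\label{eq:sym}
\begin{aligned}
(e^{i\beta Q}\psi)(\theta,s,z)&=e^{i\beta N}\psi(\theta-2\beta,s,z),\\
(T\psi)(\theta,s,z)&=\Gamma(\Theta)\psi(-\theta,-s,-z).
\end{aligned}
\end{equation}
\end{dfn}

Both symmetries act on-site. The rotors describe superconducting grains, whose charge comes in Cooper pairs, and $s,z$ are neutral. All charges are integers, and $T^2=(-1)^N=e^{i\pi Q}$, as in any system made of electrons.

An operator is \emph{supported} in a set if it belongs to the von Neumann algebra of the variables located there. It is \emph{even} if it commutes with $(-1)^N$. Throughout, $C$ and $\mu$ denote positive constants that do not depend on $L$ or on the sites involved, and that may change from line to line.

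\begin{dfn}[Surface interaction]
An operator is \emph{localized at $x$} if its norm is at most $C$ and, for every $r$, it is within $Ce^{-\mu r}$ of an operator supported in $B(x,r)$. A \emph{surface interaction} is a family $(\Phi_x)_{x\in\Lambda}$ of even self-adjoint operators such that $\Phi_x$ is localized at $x$ and $\norm{\Phi_x}\le Ce^{-\mu D(x)}$. It is \emph{symmetric} if each $\Phi_x$ commutes with $T$ and with all $e^{i\beta Q}$.
\end{dfn}

\noindent\textbf{Question (Q).} \emph{Is there a symmetric surface interaction that gives the sample a unique ground state, with a gap independent of $L$?}

\begin{thm}[Answer to (Q)]\label{thm:main}
Let $h$ satisfy Assumption \ref{ass}. There exist integers $w,\ell$ and a constant $\eta>0$ with the following property. For every multiple $L\ge 8(w+\ell)$ of $\ell$ there is a symmetric surface interaction, with constants independent of $L$, such that
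\[
H=\dG(h_\Lambda)+\sum_{x\in\Lambda}\Phi_x
\]
has a non-degenerate ground state $\Psi$, and the rest of its spectrum lies at least $\eta$ above the ground state energy.
\end{thm}

Since $\Psi$ is non-degenerate, it is invariant up to a phase under both symmetries. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proof1}.

To describe the excitations, let $\langle\cdot\rangle$ be the representative of an angle in $(-\pi,\pi]$. For an edge $e$ from $v$ to $v'$ set
\begin{equation}\label{eq:b}
b_e=\tfrac18\big(\langle\theta_{v'}-\theta_v\rangle+2\pi z_e\big)\in\R/2\pi\Z .
\end{equation}
For a path $\xi$ of edges joining two arbitrary vertices $v$ and $v'$, let $\mathsf S_\xi=\exp(i\sum_{e\in\xi}\pm b_e)$, with signs given by the orientations. Then $\mathsf S_\xi^8=e^{i(\theta_{v'}-\theta_v)}$ transfers one Cooper pair between the endpoints. In this sense $\mathsf S_\xi$ transfers the charge $1/4$.

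\begin{thm}[Fractional excitations]\label{thm:anyons}
For the Hamiltonian constructed in Theorem \ref{thm:main}, and for $p=1,\dots,7$, the following hold.
\begin{enumerate}
\item[(a)] The state $\mathsf S_\xi^p\Psi$ depends only on the endpoints $v,v'$ of $\xi$.
\item[(b)] Its mean energy exceeds that of $\Psi$ by at most $C$.
\item[(c)] It cannot be created by acting near the endpoints. For each $r$ there is $C_r$, independent of $L$, such that
\[
|\langle\Psi,YY'\,\mathsf S_\xi^p\Psi\rangle|\le C_r\norm{Y}\norm{Y'}e^{-\mu|v-v'|}
\]
for all $Y$ and $Y'$ supported in $B(v,r)$ and $B(v',r)$ respectively.
\end{enumerate}
\end{thm}

The proof is given in Section \ref{sec:proof2}.

\begin{rmk}[Scope of the results]
The interaction is bounded, but it is neither weak nor of finite range, and it depends on the angles $\theta_v$ only measurably. The rotors have infinite-dimensional Hilbert spaces, and we do not show that they can be truncated. We also do not determine the full anyon theory of the surface, so we do not identify it with a particular one of the proposals in \cite{BNQ,CFV,MKF,WPS}.
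\end{rmk}

\subsection{Quadratic Hamiltonians}

We regard a finite-dimensional one-particle space as a real Euclidean space and set $\gamma(f)=c(f)+c^*(f)$. Fix a real orthonormal basis $(e_\alpha)$ adapted to the sites. For a real-linear antisymmetric operator $A$, let
\[
\widehat A=\frac i4\sum_{\alpha,\beta}A_{\alpha\beta}\,\gamma(e_\alpha)\gamma(e_\beta).
\]
Then $[\widehat A,\gamma(f)]=i\gamma(Af)$ and $[\widehat A,\widehat B]=i\widehat{[A,B]}$. Also $\|\widehat A\|\le\frac14\sum|A_{\alpha\beta}|$. If $A=-ih$ with $h$ complex-linear and self-adjoint, then $\widehat A=\dG(h)$ up to a constant. An antilinear $A$ is a superconducting pairing. If $u$ is unitary or antiunitary, then
\begin{equation}\label{eq:Gamma}
\Gamma(u)\widehat A\,\Gamma(u)^{-1}=\pm\widehat{uAu^{-1}},
\end{equation}
with the minus sign in the antiunitary case.

Suppose that $A$ is invertible, and put $J=A|A|^{-1}$. Bringing $A$ into $2\times2$ blocks gives the following facts. The operator $\widehat A$ has a non-degenerate ground state, which depends only on $J$, and its gap is $\|A^{-1}\|^{-1}$. The expectation of $\widehat B$ in this state is $\frac14\tr(BJ)$, where the trace is taken over the real space. Finally, if $E_0$ is the ground state energy,
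\begin{equation}\label{eq:positive}
\widehat A-E_0=\frac18\sum_\alpha\zeta_\alpha^*\zeta_\alpha,\qquad
\zeta_\alpha=\gamma(|A|^{1/2}e_\alpha)-i\gamma(J|A|^{1/2}e_\alpha).
\end{equation}

\section{Removing the $\Z_2$ obstruction with fractional charges}\label{sec:onebody}

In this section each orbital has an integer \emph{weight}, to be thought of as four times its charge. The original orbitals have weight $4$.

\subsection{Two copies of an insulator}

We use the following result \cite[Theorem 3 and Appendix A]{FMP}. Let $P(k)$, $k\in\R^3$, be a smooth periodic family of finite-rank projectors with $P(-k)=\Theta P(k)\Theta^{-1}$. If its four $\Z_2$ invariants vanish, then it has a smooth periodic orthonormal frame with $\phi_b(-k)=\sum_a\Theta\phi_a(k)\varepsilon_{ab}$, where $\varepsilon$ is a constant unitary skew-symmetric matrix.

\begin{lemma}\label{lem:double}
There is a piecewise linear path $(p_t)_{t\in[0,1]}$ of invertible, self-adjoint, finite-range operators on $\ell^2(\Z^3;\C^{4m})$, commuting with time reversal, such that $p_0$ is on-site and $p_1=h_0\oplus h_0\oplus 1_{2m}$.
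\end{lemma}

\begin{proof}
Each invariant in \cite{FMP} is the degree, modulo $2$, of the determinant of a change of frame. It therefore vanishes on a family of the form $P\oplus P$. Hence both spectral projectors of $\Sigma(k)=\sgn(h_0\oplus h_0)(k)$ have frames as above. Summing over both frames, put $Y(k)=\sum_a|\phi_a(k)\rangle\langle\phi_a(0)|$. This is a smooth periodic unitary, and
\[
Y(-k)=\Theta Y(k)\Theta^{-1},\qquad Y(k)\Sigma(0)Y(k)^*=\Sigma(k).
\]
Let $R_\tau$ be the real rotation by the angle $\tau$ that mixes the summands of $\C^{2m}\oplus\C^{2m}$. The unitaries $(Y\oplus1)R_\tau(1\oplus Y^*)R_\tau^{-1}$, $\tau\in[0,\pi/2]$, join $Y\oplus Y^*$ to the identity and respect time reversal. Conjugating $\Sigma(0)\oplus1$ by them joins this on-site operator to $\Sigma\oplus1$. We continue linearly to $h_0\oplus h_0\oplus1$. Finally, we replace the path by a close polygonal one with the same endpoints, and its intermediate vertices by Fej\'er means of high order. This preserves invertibility, self-adjointness and the symmetry.
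\end{proof}

\subsection{A sphere of pairings}

The group $O(2)$ acts on the unit sphere $S^7\subset\C^4$ by the rotations $n\mapsto e^{i\vartheta}n$ and by complex conjugation.

\begin{lemma}\label{lem:mass}
There are a diagonal integer matrix $q$ on $E=\C^{17}$ and symmetric unitary matrices $M(n)$, smooth in $n\in S^7$, such that
\begin{equation}\label{eq:M}
M(e^{i\vartheta}n)=e^{i\vartheta q}M(n)e^{i\vartheta q},\qquad M(\bar n)=\overline{M(n)}.
\end{equation}
The eigenvalue $4$ of $q$ is simple, and all its other eigenvalues have even multiplicity.
\end{lemma}

\begin{proof}
On the exterior algebra of $\C^4$ consider the Clifford multiplication $\kappa(n)=(n\wedge\cdot)+(n\wedge\cdot)^*$, as in \cite{ABS}. It is self-adjoint, and
\[
\kappa(n)^2=1,\qquad\kappa(\bar n)=\overline{\kappa(n)},\qquad
\kappa(e^{i\vartheta}n)=e^{i\vartheta\deg}\kappa(n)e^{-i\vartheta\deg}.
\]
Let $\kappa_+(n)\colon\bigwedge^{\rm odd}\to\bigwedge^{\rm even}$ be its restriction, which is unitary. On $E=\bigwedge^{\rm even}\oplus\bigwedge^{\rm odd}\oplus\,\C$ define
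\[
q=\deg\oplus(-\deg)\oplus0,\qquad
M(n)=\begin{pmatrix}0&\kappa_+(n)\\ \kappa_+(n)^{\mathsf T}&0\end{pmatrix}\oplus1 .
\]
Then \eqref{eq:M} holds. The eigenvalues $4,2,0,-1,-3$ of $q$ have multiplicities $1,6,2,4,4$.
\end{proof}

After permuting the basis, $E=\C\oplus(\C^2\otimes E')$, where the first summand has weight $4$ and $\dim E'=8$. We take as orbital space
\[
\cK=(\C^m\otimes E)\oplus(\C^{2m}\otimes E')=\C^m\oplus(\C^{4m}\otimes E').
\]
The summand $\C^m$ on the right consists of the original orbitals. The other $32m$ orbitals are called \emph{additional}. Time reversal acts on $\cK$ as $\Theta$ tensored with complex conjugation on $E$ and $E'$, and we still call it $\Theta$. For $\rho\in O(2)$ let $u_\rho=e^{i\vartheta q}$ if $\rho n=e^{i\vartheta}n$, and $u_\rho=e^{i\vartheta q}\Theta$ if $\rho n=e^{i\vartheta}\bar n$. This is a representation up to signs.

We define real-linear antisymmetric operators $A(t,n)$ on $\ell^2(\Z^3;\cK)$, for $t\in[0,2]$ and $n\in S^7$. For $t\in[0,1]$ we use the second decomposition of $\cK$ and set
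\[
A(t,n)=-i\Big[\big(h_0+(1-t)h_1\big)\oplus(p_t\otimes1)\Big].
\]
For $t\in[1,2]$ we use the first one and set
\[
A(t,n)=\Big[-i\tilde h_t\otimes1+(t-1)(2-t)\,iM(n)\Theta\Big]\oplus(-i),
\]
where $\tilde h_t=(2-t)h_0+(t-1)$. The two definitions agree at $t=1$.

Since $M(n)$ is symmetric and unitary, the antilinear operator $iM(n)\Theta$ is antisymmetric and squares to $-1$. It pairs time-reversed states, as in \cite{An}, and so it anticommutes with $-i\tilde h_t\otimes1$. On the first summand we get
\[
-A(t,n)^2=\tilde h_t^2\otimes1+(t-1)^2(2-t)^2 .
\]
Thus every $A(t,n)$ is invertible, and the inverses are uniformly bounded by compactness. The family is Lipschitz in $(t,n)$, and its range is at most some $R\ge1$. By \eqref{eq:M},
\begin{equation}\label{eq:cov}
A(t,\rho n)=(\det\rho)\,u_\rho A(t,n)u_\rho^{-1}.
\end{equation}
At $t=0$ it is the direct sum of $-ih$ and an on-site operator. At $t=2$ it is on-site. At both ends it is independent of $n$.

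\subsection{Terminating the crystal}

We run through this path across the surface layer. For $w\ge4R$, let $t(x)=2$ if $x\notin\Lambda$ or $D(x)\le R$. Let $t(x)=0$ if $x\in\Lambda$ and $D(x)\ge w-R$, and interpolate linearly in $D(x)$ in between.

A \emph{texture} is a map $n\colon\Lambda_w\to S^7$. It is \emph{$\epsilon$-slow} if $|n(x)-n(y)|\le\epsilon$ for neighbouring sites. Put $A_x=A(t(x),n(x))$; outside $\Lambda_w$ the second argument is irrelevant. Define an antisymmetric operator by its blocks
\[
A[n](x,y)=\tfrac12\big(A_x(x,y)+A_y(x,y)\big).
\]

\begin{prop}\label{prop:gap}
If $w$ is large and $\epsilon$ is small, independently of $L$, then $A[n]$ is invertible and $\|A[n]^{-1}\|\le C$ for all $\epsilon$-slow textures.
\end{prop}

\begin{proof}
Let $\delta=\epsilon+1/w$. In this proof the constants do not depend on $w$ or $\epsilon$. The blocks of $A_x-A_y$ are bounded by $C\delta|x-y|$. By the Combes--Thomas estimate, $G(x,y):=A_y^{-1}(x,y)$ is bounded by $Ce^{-\mu|x-y|}$. We have
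\[
(A[n]G-1)(x,y)=\sum_{|x'-x|\le R}(A[n]-A_y)(x,x')\,A_y^{-1}(x',y),
\]
and this is bounded by $C\delta(1+|x-y|)e^{-\mu|x-y|}$. By the Schur test, $\norm G\le C$ and $\norm{A[n]G-1}\le\frac12$ for small $\delta$. So $A[n]$ has a right inverse of norm at most $2\norm G$. Being antisymmetric, it is invertible.
\end{proof}

We fix such $w$ and $\epsilon$. By the choice of $t(x)$, the operator $A[n]$ does not couple the sites outside $\Lambda$ to those inside. Nor does it couple the additional orbitals in $\Lambda\setminus\Lambda_w$ to the remaining ones. We discard both sets of orbitals and keep the notation $A[n]$. The orbitals that remain are those of Definition \ref{dfn:sample}, apart from their weights. The rows of $A[n]$ outside $\Lambda_w$ are those of $-ih_\Lambda$.

With $U_\rho=\Gamma(u_\rho)$, equations \eqref{eq:Gamma} and \eqref{eq:cov} give
\begin{equation}\label{eq:cov2}
U_\rho\widehat{A[n]}U_\rho^{-1}=\widehat{A[\rho n]}.
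\end{equation}

\section{Construction of covariant textures}\label{sec:textures}

We attach an element of $O(2)$ to each vertex. Let $\cC=O(2)^{\cV}$, with its normalized Haar measure and with $O(2)$ acting by left multiplication. We associate a texture with each $g\in\cC$, and interpolate between up to four such textures. Below, $\Delta^k$ is the standard simplex, and a \emph{cell} is a closed vertex, edge or square of $X$.

\begin{lemma}\label{lem:texture}
There is a universal constant $\lambda$ with the following property. For $0\le k\le3$ and $\omega=(g_0,\dots,g_k)\in\cC^{k+1}$ there are continuous maps $n^\omega\colon X\times\Delta^k\to S^7$, Borel in $\omega$, such that:
\begin{enumerate}
\item[(T$_1$)] on each $c\times\Delta^k$, with the cell $c$ rescaled to unit size, $n^\omega$ is $\lambda$-Lipschitz;
\item[(T$_2$)] on the $i$-th face of $\Delta^k$, $n^\omega$ is the map associated with the tuple in which $g_i$ is omitted;
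\item[(T$_3$)] $n^{\rho\omega}=\rho\, n^\omega$ for all $\rho\in O(2)$;
\item[(T$_4$)] the restriction to $c\times\Delta^k$ depends only on the values of the $g_i$ at the vertices of $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the dimension $j\le5$ of $c\times\Delta^k$.

\emph{Vertices.} For $j=0$, set $n^g(v)=g(v)n_0$, with a fixed $n_0\in S^7$.

\emph{Extending to the higher cells.} Let $j\ge1$. The induction hypothesis and (T$_2$) prescribe a map $f$ on the boundary of the convex polytope $c\times\Delta^k$. The prescriptions on different facets agree where they overlap, and $f$ has a universal Lipschitz constant.

The boundary has dimension at most $4$, so the image of $f$ is covered by $C\delta^{-4}$ balls of radius $\delta$. Its $2\delta$-neighbourhood then has volume at most $C\delta^3$. For a universal $\delta=\delta_j>0$ this is less than the volume of $S^7$.

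Fix an ordered finite $\delta$-dense subset of $S^7$ and a vertex $v_c$ of $c$. Let $y_0$ be the first point of that subset for which $y_1:=g_0(v_c)y_0$ is at distance at least $\delta$ from the image of $f$. Such a point exists by the volume bound.

Write the points of the polytope as $o+r(y-o)$, where $o$ is the barycentre, $y$ is on the boundary and $r\in[0,1]$. We define $n^\omega$ at this point by normalizing $rf(y)-(1-r)y_1$. This is possible because
\[
|rf(y)-(1-r)y_1|^2=(2r-1)^2+r(1-r)|f(y)-y_1|^2\ge\delta^2/4 .
\]
The extension has a universal Lipschitz constant. Replacing $\omega$ by $\rho\omega$ multiplies both $f$ and $g_0(v_c)$ by $\rho$ and leaves $y_0$ unchanged, which gives (T$_3$). Property (T$_4$) and measurability follow from the construction.
\end{proof}

The radial projection $\pi\colon\Lambda_w\to X$ from the centre of the cube has a universal Lipschitz constant and moves points by at most $w$. For $\sigma\in\Delta^k$, we denote by $n^\omega(\sigma)$ the texture $x\mapsto n^\omega(\pi(x),\sigma)$. Its values at neighbouring sites differ by at most $C\lambda/\ell$. We fix $\ell$ so large that all these textures are $\epsilon$-slow. Proposition \ref{prop:gap} then applies to all of them.

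\section{Construction of a symmetric ground state}\label{sec:state}

We work on the auxiliary space $L^2(\cC;\mathfrak F)$, with the on-site symmetries
\[
(\UU_\rho\psi)(g)=U_\rho\psi(\rho^{-1}g).
\]
Conjugation by $\UU_\rho$ is an action of $O(2)$ on even operators. The notions of support, localization and surface interaction are as before. The goal of this section is the following result.

\begin{prop}\label{prop:aux}
There are even, $O(2)$-invariant operators $H_x\ge0$, localized at $x\in\Lambda$, and an $O(2)$-invariant surface interaction $(\Phi'_x)$, such that
\begin{equation}\label{eq:aux}
H':=\sum_xH_x=\dG(h_\Lambda)+\sum_x\Phi'_x+{\rm const}.
\end{equation}
Moreover, $H'\Psi'=0$ and $H'\ge\eta\,(1-|\Psi'\rangle\langle\Psi'|)$ for some unit vector $\Psi'$ and some $\eta\in(0,1]$ independent of $L$.
\end{prop}

\subsection{Parallel transport}

The textures for which $A[n]$ is invertible form an open subset of a product of spheres. Over this set, the ground states of $\widehat{A[n]}$ form a smooth line bundle.

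Along a path of such textures let $J=A|A|^{-1}$ and $K=\frac12J\dot J$. Since $J^2=-1$, the matrix $K$ is antisymmetric and $\dot J=[K,J]$. Define
\begin{equation}\label{eq:transport}
\dot W=-i\widehat KW,\qquad\dot O=KO,\qquad W_0=1,\quad O_0=1.
\end{equation}
Then $W\gamma(f)W^*=\gamma(Of)$, and $O$ intertwines the initial and the current $J$. Hence $W$ maps ground states to ground states. The expectation of $\widehat K$ is $\frac14\tr(KJ)=\frac18\tr\dot J=0$. So $W$ restricts to Berry's parallel transport on the line bundle.

For a two-parameter family, the Berry curvature is the expectation of $i[\widehat K_1,\widehat K_2]$. It is therefore the closed form
\begin{equation}\label{eq:curv}
\cF=-\tfrac1{16}\tr\big(J[\partial_1J,\partial_2J]\big)\,d\sigma_1\wedge d\sigma_2 .
\end{equation}

Let $\cL_g$ be the ground state line for the texture $n^g$. Let $W(g_0,g_1)$ be the unitary \eqref{eq:transport} at the end of the path $n^{(g_0,g_1)}$, and set
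\[
\cB(g_0,g_1,g_2)=\int_{\Delta^2}(n^{(g_0,g_1,g_2)})^*\cF .
\]
Stokes' theorem holds for Lipschitz maps. Applying it on $\Delta^2$ and on $\Delta^3$, and using (T$_2$), we obtain
\begin{gather}
W(g_1,g_2)W(g_0,g_1)=e^{i\cB(g_0,g_1,g_2)}W(g_0,g_2)\quad\text{on }\cL_{g_0},\label{eq:hol}\\
\cB(g_1,g_2,g_3)-\cB(g_0,g_2,g_3)+\cB(g_0,g_1,g_3)=\cB(g_0,g_1,g_2).\label{eq:cocycle}
\end{gather}
The second identity holds in $\R$, and not only modulo $2\pi$. This is the reason for including $k=3$ in Lemma \ref{lem:texture}.

Under $n\mapsto\rho n$, the matrix $J$ becomes $(\det\rho)u_\rho Ju_\rho^{-1}$. Now $K$ is quadratic in $J$, and $\cF$ is cubic. By (T$_3$) and \eqref{eq:Gamma}, it follows that
\begin{equation}\label{eq:covW}
U_\rho W(g_0,g_1)U_\rho^{-1}=W(\rho g_0,\rho g_1),\qquad\cB(\rho\omega)=(\det\rho)\,\cB(\omega).
\end{equation}

\subsection{Cancelling the Berry phase}

Define
\[
\cA(g_0,g_1)=\int_\cC\cB(g_0,g_1,g)\,dg,\qquad
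\widetilde W(g_0,g_1)=e^{-i\cA(g_0,g_1)}W(g_0,g_1).
\]

\begin{lemma}\label{lem:flat}
For all configurations and all $\rho\in O(2)$,
\begin{align*}
\widetilde W(g_1,g_2)\widetilde W(g_0,g_1)&=\widetilde W(g_0,g_2)\quad\text{on }\cL_{g_0},\\
U_\rho\widetilde W(g_0,g_1)U_\rho^{-1}&=\widetilde W(\rho g_0,\rho g_1).
\end{align*}
\end{lemma}

\begin{proof}
Integrating \eqref{eq:cocycle} over $g_3$ gives
\[
\cA(g_1,g_2)-\cA(g_0,g_2)+\cA(g_0,g_1)=\cB(g_0,g_1,g_2).
\]
Together with \eqref{eq:hol}, this proves the first identity. By \eqref{eq:covW} and invariance of the Haar measure, $\cA(\rho g_0,\rho g_1)=(\det\rho)\cA(g_0,g_1)$. The second identity follows, because $U_\rho$ is antilinear exactly when $\det\rho=-1$.
\end{proof}

Fix $g_*\in\cC$ and a unit vector $\Omega\in\cL_{g_*}$. Let $V$ be the unitary that multiplies $\psi(g)$ by $V(g)=\widetilde W(g_*,g)$, and set
\[
\Psi'(g)=V(g)\Omega .
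\]

\begin{lemma}\label{lem:inv}
For every $\rho\in O(2)$, the vector $\UU_\rho\Psi'$ is a multiple of $\Psi'$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:flat}, $\Psi'(g')=\widetilde W(g,g')\Psi'(g)$ for all $g,g'$. Hence
\[
(\UU_\rho\Psi')(g)=U_\rho\widetilde W(\rho^{-1}g_*,\rho^{-1}g)\Psi'(\rho^{-1}g_*)=V(g)\,U_\rho\Psi'(\rho^{-1}g_*).
\]
By \eqref{eq:cov2}, the vector $U_\rho\Psi'(\rho^{-1}g_*)$ lies in $\cL_{g_*}$. It is thus a multiple of $\Omega$, and it does not depend on $g$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:aux}}

Let $A_*=A[n^{g_*}]$, and let $\zeta_\alpha$ be the operators \eqref{eq:positive} for $A_*$. For $v\in\cV$ let $\Pi_v$ be the projector onto functions that do not depend on $g(v)$. Set $\Pi_x=1$ for $x\notin\cV$, and
\[
H^0_x=\frac18\sum_{\alpha\text{ at }x}\zeta_\alpha^*\zeta_\alpha+(1-\Pi_x).
\]
The sum of these terms is $\widehat A_*-E_0+\sum_v(1-\Pi_v)$. Its kernel is spanned by the constant function $\Omega$. By Proposition \ref{prop:gap}, its gap is at least some $\eta\in(0,1]$ independent of $L$. Therefore $\sum_xVH_x^0V^*$ annihilates $\Psi'$ and is bounded below by $\eta(1-|\Psi'\rangle\langle\Psi'|)$.

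This operator need not be symmetric. By Lemma \ref{lem:inv}, however, all its conjugates under $O(2)$ annihilate $\Psi'$ and obey the same lower bound. So does their average, which is the sum of the terms
\[
H_x=\int_{O(2)}\UU_\rho VH_x^0V^*\UU_\rho^{-1}\,d\rho .
\]
These terms are even, non-negative and invariant.

Lemma \ref{lem:local} in the Appendix shows that $VH_x^0V^*$ is localized at $x$. It also shows that $V\widehat A_*V^*-\dG(h_\Lambda)$ is the sum of a surface interaction and a constant. The terms $V(1-\Pi_v)V^*$ are located on $X$, so they form a surface interaction too. Averaging preserves supports, does not increase norms and fixes $\dG(h_\Lambda)$. This gives the localization of $H_x$, and \eqref{eq:aux}. \qed

\section{Returning to integer charges}\label{sec:gauge}

The model of Proposition \ref{prop:aux} is not yet of the form required in Definition \ref{dfn:sample}, since it has local operators of charge $1/4$. We now remove them.

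\subsection{The additional orbitals}

Write $g(v)=(\varphi_v,s_v)$, where $g(v)n=e^{i\varphi_v}n$ if $s_v=1$, and $g(v)n=e^{i\varphi_v}\bar n$ if $s_v=-1$. Rotations shift $\varphi_v$. Time reversal sends $(\varphi_v,s_v)$ to $(-\varphi_v,-s_v)$.

For $x\in\Lambda_w$ choose a nearest vertex $v(x)$. Let $N_{x,q}$ count the electrons at $x$ in orbitals of weight $q$. We conjugate all operators by
\[
\exp\Big(i\sum_{x\in\Lambda_w}\sum_q(4-q)\,\varphi_{v(x)}N_{x,q}\Big).
\]
This is a product of commuting even unitaries with supports of bounded diameter. It commutes with time reversal and with $\dG(h_\Lambda)$, and it turns the rotations into
\begin{equation}\label{eq:newU}
(\UU_\vartheta\psi)(\varphi,s)=e^{4i\vartheta N}\psi(\varphi-\vartheta,s).
\end{equation}
So Proposition \ref{prop:aux} also holds with all orbitals of weight $4$, which we assume from now on.

For $j\in\Z_8^\cV$ let $(S_j\psi)(\varphi,s)=\psi(\varphi-\pi j/4,s)$, and let $S$ be the operator with $j\equiv1$. By \eqref{eq:newU}, $S=(-1)^N\UU_{\pi/4}$. Hence $S$ commutes with every even invariant operator, and $\Psi'$ is an eigenvector of $S$.

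We conjugate once more, by $e^{ip_0\varphi_{v_0}}$ for a single vertex $v_0$ and a suitable integer $p_0$. This unitary commutes with time reversal, and with the rotations up to a phase. It therefore preserves the conclusions of Proposition \ref{prop:aux}, and we can arrange that
\begin{equation}\label{eq:neutral}
S\Psi'=\Psi'.
\end{equation}

\subsection{Coupling to a $\Z_8$ gauge field}

Add a variable $a_e\in\Z_8$ on each edge. It is unaffected by rotations and changes sign under time reversal. The \emph{gauge transformation} $\mathcal G_j$ acts as $S_j$ together with $|a\rangle\mapsto|a+dj\rangle$, where $(dj)_e=j_{v'}-j_v$ for $e=(v,v')$. We call $a$ \emph{flat} on a subcomplex if its circulation around each square of the subcomplex vanishes.

The operators $H_x$ have tails, which cannot be coupled to a general gauge field. We cut each of them off before it reaches a square with non-zero circulation, in a way that preserves positivity.

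Let $\EE_{x,r}$ be the conditional expectation onto the operators supported in $B(x,r)$. It is obtained by taking the normalized trace over the fermions outside the ball, and the expectation in the constant function for the variables $g(v)$ outside the ball. It is positive and contractive, and it commutes with the symmetries. Put
\[
H_{x,0}=0,\qquad H_{x,r}=\EE_{x,r}H_x\quad(1\le r\le L/4),\qquad H_{x,\infty}=H_x .
\]
These operators are non-negative, even and invariant, and $\norm{H_{x,r}-H_x}\le Ce^{-\mu r}$.

For integers $1\le r\le L/4$, let $X(x,r)$ be the intersection of $X$ with the smallest box that has corners in $\ell\Z^3$ and contains $B(x,r)\cap[0,L]^3$. This box has sides shorter than $L$, so it does not meet two opposite faces of the cube. Hence $X(x,r)$ is empty or is a union of at most three mutually adjacent faces of the box. In the latter case it is contractible. Put $X(x,0)=\emptyset$ and $X(x,\infty)=X$. These sets increase with $r$, and the non-empty ones are connected and simply connected.

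Let $r_x(a)\in\{0,\dots,\lfloor L/4\rfloor,\infty\}$ be the largest $r$ such that $a$ is flat on $X(x,r)$. Choose $j=j(x,a)$ with $dj=a$ on $X(x,r_x(a))$, and define
\begin{equation}\label{eq:gauged}
H_x^{\rm g}=\sum_aS_j\,H_{x,r_x(a)}\,S_j^{-1}\otimes|a\rangle\langle a| .
\end{equation}
On $X(x,r)$ the function $j$ is unique up to a constant. The operator $H_{x,r}$ commutes with $S$ and involves no vertex outside $X(x,r)$. So \eqref{eq:gauged} does not depend on the choice of $j$. It follows that $H_x^{\rm g}$ commutes with gauge transformations, rotations and time reversal. Clearly $H_x^{\rm g}\ge0$.

For $r\le L/4$, replace $r_x(a)$ by $\min(r_x(a),r)$ in \eqref{eq:gauged}. This changes $H_x^{\rm g}$ by at most $Ce^{-\mu r}$ and produces an operator supported in $B(x,r+\ell)$. Since $\Lambda$ has diameter $L$, this proves that $H_x^{\rm g}$ is localized at $x$.

Let $F_c$ be the projector onto non-zero circulation of $a$ around the square $c$, and define
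\[
H^{\rm g}=\sum_xH_x^{\rm g}+\sum_cF_c .
\]

\begin{lemma}\label{lem:gaugegap}
On the gauge-invariant subspace, $H^{\rm g}$ has a one-dimensional kernel, and the rest of its spectrum lies in $[\eta,\infty)$.
\end{lemma}

\begin{proof}
The operator $H^{\rm g}$ is diagonal in $a$. If $a$ is not flat on $X$, then $H^{\rm g}\ge1$, because all terms are non-negative.

Since $X$ is a sphere, the flat fields form the gauge orbit of $a=0$, whose stabilizer consists of the constant $j$. Restriction to $a=0$ therefore identifies the gauge-invariant vectors of the flat sector with the $S$-invariant vectors of $L^2(\cC;\mathfrak F)$. Under this identification $H^{\rm g}$ acts as $H'$. The claim follows from Proposition \ref{prop:aux} and \eqref{eq:neutral}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

\emph{Step 1. The bulk is unchanged.} Let $\EE$ be the expectation in the constant function of all the variables $g(v)$. It produces purely fermionic operators, which are gauge invariant. It also preserves localization and symmetry. Applying $\EE$ to \eqref{eq:aux} and subtracting, we find
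\begin{equation}\label{eq:final}
H^{\rm g}=\dG(h_\Lambda)+\sum_x\big(H_x^{\rm g}-\EE H_x+\EE\Phi'_x\big)+\sum_cF_c+{\rm const}.
\end{equation}
Suppose that $D(x)\ge\ell+2$, and let $r=\min(D(x)-\ell-1,\lfloor L/4\rfloor)$. Then $X(x,r)$ is empty, and both $H_x^{\rm g}$ and $\EE H_x$ are within $Ce^{-\mu r}$ of $H_{x,r}$. As $D(x)\le L/2$, we obtain
\[
\norm{H_x^{\rm g}-\EE H_x}\le Ce^{-\mu D(x)}.
\]
The same bound holds for the remaining $x$ after enlarging $C$. Assign each $F_c$ to a vertex of $c$. Then \eqref{eq:final} is the sum of $\dG(h_\Lambda)$, a constant, and a surface interaction whose terms are symmetric and gauge invariant.

\emph{Step 2. Solving the gauge constraint.} Write
\[
\varphi_v=(\theta_v+2\pi y_v)/8,\qquad\theta_v\in[0,2\pi),\quad y_v\in\Z_8 .
\]
For $e=(v,v')$, the angle
\[
b_e=\varphi_{v'}-\varphi_v-\pi a_e/4
\]
is gauge invariant and satisfies $8b_e=\theta_{v'}-\theta_v$ modulo $2\pi$. So it has the form \eqref{eq:b} for a unique $z_e\in\Z_8$.

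The change of variables $(\varphi,s,a)\mapsto(\theta,y,s,z)$ preserves the measure. It consists of a relabelling at each vertex, followed by permutations of the edge variables controlled by the endpoints. The resulting unitary therefore enlarges supports by at most $\ell$.

In the new variables, $\mathcal G_j$ shifts $y$ and nothing else. The gauge-invariant subspace thus consists of the functions of $(\theta,s,z)$, and it is the Hilbert space of Definition \ref{dfn:sample}. Restricting a gauge-invariant operator to it amounts to taking the expectation in the constant function of $y$. This preserves localization and does not increase norms.

\emph{Step 3. The symmetries.} The rotation $\UU_\vartheta$ shifts each $\theta_v$ by $8\vartheta$ and fixes $b_e$, hence $z_e$. So $\UU_{\beta/4}$ restricts to $e^{i\beta Q}$ as given in \eqref{eq:sym}. Time reversal changes the signs of $\theta_v$, $s_v$ and $b_e$. Since $\langle\cdot\rangle$ is odd almost everywhere, it also changes the sign of $z_e$, and it restricts to $T$.

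We let $H$ be the restriction of $H^{\rm g}$, minus the constant in \eqref{eq:final}. Lemma \ref{lem:gaugegap} completes the proof. \qed

\begin{rmk}[The r\^ole of the dimension]
The fact that the invariants have order two was used in Lemma \ref{lem:double}. The fact that the boundary is two-dimensional was used in Lemma \ref{lem:gaugegap}. On the edge of a planar sample there are no squares, so no local term can select a gauge orbit. The argument therefore gives no unique ground state for the edge of a quantum spin Hall insulator.
\end{rmk}

\subsection{Proof of Theorem \ref{thm:anyons}}\label{sec:proof2}

In the identification of Lemma \ref{lem:gaugegap}, $\Psi$ corresponds to $\Psi'$, and $\mathsf S_\xi$ acts as $e^{i(\varphi_{v'}-\varphi_v)}$. This proves (a).

Since $H_x\ge0$ and $H'\Psi'=0$, we have $H_x\Psi'=0$ for every $x$. The excess energy is therefore at most $\sum_x\|[H_x,e^{ip(\varphi_{v'}-\varphi_v)}]\|$. This sum is bounded because the $H_x$ are localized, which proves (b).

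For (c) we use the exponential clustering theorem \cite{HK}, in the following form. Let a sum of localized even terms have a non-degenerate ground state and a gap at least $\eta$. If $Y_1,Y_2$ have the same parity and are supported in balls of radius $r$ around $v,v'$, then
\[
|\langle Y_1Y_2\rangle-\langle Y_1\rangle\langle Y_2\rangle|\le C_r\norm{Y_1}\norm{Y_2}e^{-\mu|v-v'|}.
\]
Its proof uses only the gap and the Lieb--Robinson bound, and the latter does not depend on the dimension of the on-site spaces \cite{NSY}.

We may assume that $|v-v'|$ is large compared with $r+\ell$. We may also assume that $Y$ and $Y'$ have the same definite parity, since opposite parities give zero. By Step 2 above, we can regard them as gauge-invariant operators supported in balls of radius $r+\ell$.

The ground state is the normalized sum of the orthonormal vectors $\mathcal G_j(\Psi'\otimes|0\rangle)$, with $j$ taken modulo constants. Hence
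\[
\langle\Psi,YY'\mathsf S_\xi^p\Psi\rangle=\sum_j\Big\langle S_j\Psi'\otimes|dj\rangle,\;YY'e^{ip(\varphi_{v'}-\varphi_v)}\,\Psi'\otimes|0\rangle\Big\rangle .
\]
A term vanishes unless $dj$ is supported on edges located in the two balls. The surface remains connected after removing slightly larger patches around $v$ and $v'$. So we may take $j=j_1+j_2$, with $j_1$ supported near $v$ and $j_2$ near $v'$. This leaves at most $C_r$ terms. Each has the form $\langle\Psi',Y_1Y_2\Psi'\rangle$, where
\[
Y_1=S_{j_1}^{-1}\langle dj_1|Y|0\rangle\,e^{-ip\varphi_v},\qquad
Y_2=S_{j_2}^{-1}\langle dj_2|Y'|0\rangle\,e^{ip\varphi_{v'}} .
\]
Gauge invariance of $Y$ gives $SY_1S^{-1}=e^{i\pi p/4}Y_1$. Since $S\Psi'=\Psi'$ and $p$ is not a multiple of $8$, it follows that $\langle\Psi',Y_1\Psi'\rangle=0$. The clustering theorem, applied to $H'$, gives (c). \qed

\appendix

\section{Locality estimates}

We prove here the estimates used in Section \ref{sec:state}.

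\begin{lemma}\label{lem:local}
The operator $V\zeta_\alpha V^*$ is localized at the site of $e_\alpha$, and $V\Pi_vV^*$ is localized at $v$. Moreover, $V\widehat A_*V^*-\dG(h_\Lambda)$ is the sum of a surface interaction and a constant.
\end{lemma}

\begin{proof}
\emph{Step 1. An algebra of matrices.} Consider block matrices $Z(\omega)$ that depend on a tuple $\omega$ of configurations, and possibly on other parameters. Call such a family \emph{local} if, uniformly in all parameters,
\begin{align}
|Z(\omega)(x,y)|&\le Ce^{-\mu|x-y|},\label{eq:A1}\\
|Z(\omega)(x,y)-Z(\omega')(x,y)|&\le Ce^{-\mu r}\quad\text{if }\omega=\omega'\text{ on }B(x,r).\label{eq:A2}
\end{align}
Call it \emph{superficial} if, in addition, $|Z(\omega)(x,y)|\le Ce^{-\mu D(x)}$. Two bounds on the same quantity can be combined by taking their geometric mean, and we do so without comment.

Local families are closed under sums, products and transposition. They are also closed under integration over a parameter or a configuration with respect to a measure of bounded mass. The superficial families form a two-sided ideal.

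If $Z$ is local and $Z^{-1}$ is uniformly bounded, then $Z^{-1}$ is local. Here \eqref{eq:A1} is the Combes--Thomas estimate, and \eqref{eq:A2} follows from
\[
Z(\omega)^{-1}-Z(\omega')^{-1}=Z(\omega)^{-1}\big(Z(\omega')-Z(\omega)\big)Z(\omega')^{-1}.
\]
If $K_\tau$ is local, so is the solution of $\dot O=KO$, $O_0=1$, on $[0,1]$. Here \eqref{eq:A1} follows from the Dyson series in the submultiplicative norm $\sup_x\sum_y|Z(x,y)|e^{\mu'|x-y|}$, with $\mu'<\mu$, and \eqref{eq:A2} follows from Duhamel's formula.

\emph{Step 2. The matrices of Section \ref{sec:state}.} By (T$_1$) and (T$_4$), the family $A[n^\omega(\sigma)]$ is local and its $\sigma$-derivatives are superficial. These derivatives exist almost everywhere; site by site, we set the derivative of the texture to zero where it does not exist.

The spectrum of $A$ lies in two fixed segments of the imaginary axis, away from $0$. Hence $J$ and $|A|^{1/2}$ are Cauchy integrals of resolvents, and they are local. Differentiating the integral shows that $\partial_\sigma J$ is superficial.

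Let $K_\tau(g)$, $O_\tau(g)$ and $W_\tau(g)$ be the objects in \eqref{eq:transport} for the path $n^{(g_*,g)}$. Then $K_\tau$ is superficial, $O_\tau$ is local, and $O_\tau-1=\int_0^\tau KO$ is superficial. By \eqref{eq:curv}, $\cA(g_*,g)=\sum_x\cA_x(g)$, where $\cA_x$ is the trace of the diagonal block at $x$ of a local family.

\emph{Step 3. Fermionic operators.} The operator $V\gamma(f)V^*$ is multiplication by $\gamma(O_1(g)f)$. So the coefficients of $V\zeta_\alpha V^*$ are columns of local families. We truncate these columns to a ball of radius $r$, and replace $g$ by $g_*$ outside that ball. By \eqref{eq:A1} and \eqref{eq:A2}, the error is at most $Ce^{-\mu r}$. This proves the first claim.

Likewise, $V\widehat A_*V^*$ is the quadratic operator with matrix $O_1A_*O_1^{\mathsf T}$. This matrix differs from $-ih_\Lambda$, extended by zero to the additional orbitals, by a superficial family. Grouping the terms of the difference by rows gives a surface interaction. This proves the last claim.

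\emph{Step 4. The projectors.} We have
\[
(V\Pi_vV^*\psi)(g)=\int_{O(2)}V(g)V(g')^*\,\psi(g')\,dg'(v),
\]
where $g'=g$ away from $v$. We approximate $V(g)V(g')^*$ uniformly, within $Ce^{-\mu r}$, by an operator that acts on the fermions in $B(v,r)$ and depends only on the configurations in that ball. This suffices, because the integral is taken against a probability measure.

The scalar factor involves $\sum_x(\cA_x(g)-\cA_x(g'))$. The terms of this sum are bounded by $Ce^{-\mu|x-v|}$. Those with $|x-v|\le r/2$ change by at most $Ce^{-\mu r}$ when both configurations are replaced by $g_*$ outside $B(v,r)$. So the whole sum changes by at most $Ce^{-\mu r}$.

For the other factor, differentiate $W_\tau(g')^*W_\tau(g)$ and conjugate by $W_1(g')$. This shows that $W_1(g)W_1(g')^*$ is the time-ordered exponential of $-i\widehat Z_\tau$, where
\[
Z_\tau=O_1(g')O_\tau(g')^{\mathsf T}\big(K_\tau(g)-K_\tau(g')\big)O_\tau(g')O_1(g')^{\mathsf T}.
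\]
The family $Z_\tau$ is local. Since $g$ and $g'$ differ only at $v$, \eqref{eq:A1} and \eqref{eq:A2} give
\[
|Z_\tau(x,y)|\le Ce^{-\mu(|x-v|+|y-v|)}.
\]
Now delete the blocks outside $B(v,r)$, and replace the configurations by $g_*$ outside this ball. The sum of the absolute values of the changes in the entries of $Z_\tau$ is at most $Ce^{-\mu r}$. Hence $\widehat Z_\tau$ changes by at most $Ce^{-\mu r}$ in norm. By Duhamel's formula, so does its time-ordered exponential.
\end{proof}

\end{document}
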